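\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[all]{xy}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{teo}{Theorem}
\newtheorem{lem}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[teo]{Definition}
\newtheorem{rem}[teo]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\Eu}{\operatorname{Eu}}
\newcommand{\Spec}{\operatorname{Spec}}

\begin{document}

\title{Prime Fano manifolds from elliptic curves}
\author{Claude}
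\date{Autonomous unpublished manuscript}

\begin{abstract}
To an elliptic curve with a line bundle of degree $2n$ we attach a
compactification of $\CC^{2n}$ which is smooth outside a line. Its general
linear sections of codimension two are Fano manifolds of Picard number one and
index one, whose degree is $n$ times a tangent number. The first case is a new
family of prime Fano fourfolds, of degree $48$, and we compute its Chern and
Hodge numbers. We also show that these manifolds smooth linear sections of the
Hibi varieties of crown posets.
\end{abstract}

\maketitle

\section{Introduction}

A complex Fano manifold is \emph{prime} if its canonical bundle generates its
Picard group. In dimension three there are ten families. In dimension four, the
Fano manifolds of index at least two are known (see \cite{mukai}), but finding
the prime ones is an open problem. Mori theory has no grip on them, and the main
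difficulty is to construct them at all.

The standard examples are due to K\"uchle, who listed the fourfolds of index one
cut out by completely reducible homogeneous bundles on Grassmannians
\cite{kuchle}, and the weighted complete intersections \cite{kuchle2}. Weighted
Grassmannians \cite{wgr} and, in higher dimension, spin representations \cite{fm}
have since been used as well. Ottem and Rennemo \cite{or} took another route.
They start from a singular Fano variety whose singular locus is small compared to
its index, so that a linear section can avoid the singularities and still be
Fano.

In this paper we build a series of ambient varieties with this property, which
have moduli. Fix an integer $n\geq 3$, an elliptic curve $C$, and a line bundle
$L$ of degree $2n$ on $C$. Choose two factorizations
$$L=A_1\otimes B_1=A_2\otimes B_2$$
into line bundles of degree $n$, with $A_1,B_1,B_2$ pairwise non-isomorphic. Cup
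product with a class $e\in H^1(L^{-1})\simeq\CC^{2n}$ gives two matrices of size
$n$,
$$\mu_i(e):H^0(A_i)\longrightarrow H^1(B_i^{-1}).$$
Let $W_i=H^0(A_i)\oplus H^1(B_i^{-1})$, and let $\gamma_i(e)\in\bigwedge^nW_i$ be
the Pl\"ucker vector of the graph of $\mu_i(e)$, for a fixed basis of $H^0(A_i)$.
Its coordinates are the minors of $\mu_i(e)$ of all sizes, from $0$ to $n$. Set
$$X=\overline{\{[\gamma_1(e)+\gamma_2(e)],\ e\in H^1(L^{-1})\}}\ \subset\
\PP:=\PP\big(\textstyle\bigwedge^nW_1\oplus\bigwedge^nW_2\big).$$
Let $\ell\subset\PP$ be the line on which all the coordinates vanish, except
those given by the two determinants. Denote by $H$ the hyperplane class. Finally,
define the tangent numbers by $\tan x=\sum_{n\geq1}\tau_n\,x^{2n-1}/(2n-1)!$.

\begin{teo}\label{main}
The variety $X$ has dimension $2n$ and is smooth outside $\ell$. A general linear
section $V$ of codimension two is a prime Fano manifold of dimension $2n-2$, with
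very ample anticanonical class $-K_V=H$. Moreover
$$(-K_V)^{2n-2}=n\,\tau_n,\qquad H^3(V,\ZZ)\simeq H^1(C,\ZZ)(-1).$$
In particular $C$ is the intermediate Jacobian attached to $H^3(V)$.
\end{teo}

The degrees in dimensions $4,6,8$ are $48$, $1088$, $39680$. Since $b_3(V)=2$,
the Lefschetz theorem shows that $V$ does not deform to a weighted complete
intersection. Nor does it deform to a complete intersection of ample divisors in
a projective manifold with $b_3=0$, such as a flag variety or a smooth spherical
variety. In dimension four we can be more precise.

\begin{teo}\label{four}
For $n=3$, the prime Fano fourfold $V$ has $h^0(-K_V)=16$ and
$$c_1^4=48,\quad c_1^2c_2=84,\quad c_1c_3=6,\quad c_2^2=153,\quad c_4=33,$$
$$h^{1,1}=1,\quad h^{1,2}=1,\quad h^{1,3}=2,\quad h^{2,2}=29.$$
Its smooth anticanonical divisors are Calabi--Yau threefolds of Picard number
one, with $H^3=48$, $c_2H=84$ and Euler number $-78$.
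\end{teo}

The degree $48$ does not occur in the table of \cite{kuchle}, and the fourfold of
\cite{or} has torsion in $H^3$, which $V$ has not. To our knowledge all the
manifolds of Theorem~\ref{main} are new.

They also solve a smoothing problem. The \emph{crown} is the poset whose Hasse
diagram is a cycle of length $2n$, with minimal and maximal elements alternating.
Its \emph{Hibi variety} $X_0$ is the Gorenstein toric Fano variety defined by its
order polytope \cite{hibi,stanley}.

\begin{teo}\label{toric}
For a given $n$, the manifolds $V$ are all deformation equivalent, and a general
linear section of $X_0$ of codimension two is a flat limit of such manifolds.
Moreover $h^0(-K_V)+2$ is the Lucas number of index $2n$.
\end{teo}

Smoothings of the nodal Calabi--Yau threefold sections of Hibi varieties were
studied by Miura \cite{miura}, using deformation theory. For the crown with six
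elements, Theorems~\ref{four} and~\ref{toric} give an explicit smoothing and
extend it to a Fano fourfold.

\smallskip
The main step is to identify $X\setminus\ell$ with a smooth moduli space $\cM$ of
rank two bundles with a section. We control this space through its maps to two
Grassmannians:
$$\xymatrix{
H^1(L^{-1})\ \ar@{^{(}->}[r] & \cM\ar[r]^-{\sim}\ar[dl]_{\varphi_1}\ar[dr]^{\varphi_2}
& X\setminus\ell & \ V\ar@{_{(}->}[l]\\
\Gr(n,W_1) & & \Gr(n,W_2) &
}$$
The geometry of such pairs, and its relation with spaces of extensions, is due to
Bertram \cite{bertram} and Thaddeus \cite{thaddeus}. The variety $X$ is a master
space in the spirit of \cite{thaddeus2}, and it is Euler-symmetric in the sense
of Fu and Hwang \cite{fh}. The matrices $\mu_i$ are the classical ones giving
determinantal equations of curves and their secant varieties \cite{eks}.

In Section 2 we prove Theorem~\ref{main}, except for the degree. Intersection
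numbers are computed by localization in Section 3, and the toric degeneration is
the subject of Section 4.

\section{Proof of Theorem~\ref{main}}

\subsection{A moduli space of pairs}

\begin{defi}
A \emph{pair} consists of a rank two bundle $E$ on $C$, endowed with an
isomorphism $\delta:\det E\to L$, and of a section $s\in H^0(E)$. Isomorphisms of
pairs preserve $\delta$ and $s$. A pair is \emph{admissible} if $s\neq0$ and the
divisor $D$ of zeros of $s$ has degree $j<n$.
\end{defi}

We use $\delta$ to regard wedge products as sections of $L$. A pair with $s\neq0$
yields an extension
\begin{equation}\label{ext}
0\longrightarrow\cO(D)\longrightarrow E\stackrel{s\wedge}{\longrightarrow}
L(-D)\longrightarrow0,
\end{equation}
with some class $\epsilon\in H^1(L^{-1}(2D))$, and $s$ is the canonical section
$1_D$ of $\cO(D)$. This is a bijection between isomorphism classes of such pairs
and couples $(D,\epsilon)$. For fixed $j<n$, these couples form a vector bundle
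of rank $2n-2j$ over the symmetric power $C^{(j)}$. Let $\cM$ be the stack of
admissible pairs, and $\cM_j$ the locus where $\deg D=j$.

\begin{lem}\label{smooth}
The stack $\cM$ is a smooth irreducible algebraic space of finite type, of
dimension $2n$. It contains $\cM_0=H^1(L^{-1})$ as a dense open subset.
\end{lem}

\begin{proof}
Admissibility is an open condition on the algebraic stack of all pairs, and $\cM$
is of finite type by \eqref{ext}. An automorphism of an admissible pair is the
identity on $\cO(D)$ and on $L(-D)$. It is therefore trivial, because
$H^0(L^{-1}(2D))=0$. So $\cM$ is an algebraic space.

As in \cite[\S2]{thaddeus}, deformations and obstructions lie in the first and
second hypercohomology groups of the complex
\begin{equation}\label{complex}
\ad E\longrightarrow E,\qquad f\mapsto f(s),
\end{equation}
placed in degrees $0$ and $1$. Its kernel is $L^{-1}(2D)$, and its cokernel is
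the torsion sheaf $E|_D$. Hence there is no obstruction, and the tangent space
has dimension $(2n-2j)+2j=2n$. Since $\dim\cM_j=2n-j$, the open subset $\cM_0$ is
dense.
\end{proof}

Let $\lambda\in\CC^*$ act on $\cM$ by replacing $\delta$ with
$\lambda^{-1}\delta$. This sends $(D,\epsilon)$ to $(D,\lambda\epsilon)$. The
fixed points are the split pairs $x_D=(D,0)$, and the orbit of $(D,\epsilon)$
tends to $x_D$ when $\lambda\to0$.

\subsection{Two maps to Grassmannians}

We drop the index $i$ when it plays no role. For an admissible pair, the sheaf
$Q=E/\cO s$ is an extension of $L(-D)$ by a torsion sheaf of length $j$. Thus
$H^1(Q\otimes B^{-1})=0$, and $\Gamma=H^0(Q\otimes B^{-1})$ has dimension $n$.
The wedge product with $s$ and the coboundary define a map
$$\Gamma\longrightarrow H^0(A)\oplus H^1(B^{-1})=W.$$
The kernel of the second component is $H^0(E\otimes B^{-1})$. So the kernel of
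the whole map is $H^0(B^{-1}(D))=0$. In a family of admissible pairs $Q$ is flat
over the base, since $s$ is injective on each fibre, and the construction
commutes with base change. We obtain morphisms
$$\varphi_i:\cM\longrightarrow\Gr(n,W_i).$$
They are equivariant if $\CC^*$ acts with weight $0$ on $H^0(A_i)$ and weight $1$
on $H^1(B_i^{-1})$.

Let $\iota:H^1(B^{-1})\to H^1(B^{-1}(D))$ be the natural surjection. Its kernel
is $H^0(B^{-1}(D)|_D)$, which Serre duality identifies with the annihilator of
$H^0(B(-D))\subset H^0(B)$. We have
\begin{equation}\label{graph}
\Gamma=\{(a,b)\in H^0(A(-D))\oplus H^1(B^{-1}),\ \iota(b)=\epsilon\cdot a\}.
\end{equation}
Indeed, one inclusion follows from the functoriality of the coboundary, and both
sides have dimension $n$. On $\cM_0$ we recover the graph of $\mu(e)$.

\begin{lem}\label{mult}
Let $D$ be an effective divisor of degree $j<n$.
\begin{enumerate}
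\item The line bundles $A_1(-D)$ and $B_1(-D)$ have no common base point.
\item The product map
$\bigoplus_{i=1,2}H^0(A_i(-D))\otimes H^0(B_i(-D))\to H^0(L(-2D))$ is onto.
\end{enumerate}
\end{lem}

\begin{proof}
If $n-j\geq2$, (1) is clear and the summand $i=1$ is enough for (2). For
$n-j\geq3$ this is Mumford's theorem \cite{mumford}: on a curve of genus $g$, the
product map of two line bundles of degrees at least $2g+1$ and $2g$ is onto. For
$n-j=2$, source and target have dimension four, and the kernel is
$H^0(A_1^{-1}\otimes B_1)=0$ by the base point free pencil trick.

If $n-j=1$, write $A_i(-D)=\cO(p_i)$ and $B_i(-D)=\cO(q_i)$. The points
$p_1,q_1,q_2$ are distinct. This gives (1), and shows that $p_1+q_1$ and
$p_2+q_2$ are distinct members of the pencil $|L(-2D)|$, whence (2).
\end{proof}

\begin{prop}\label{mono}
The morphism $(\varphi_1,\varphi_2)$ is injective and unramified. In particular
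$\cM$ is a quasi-projective variety.
\end{prop}

\begin{proof}
By \eqref{graph}, the projection of $\Gamma_1$ to $H^0(A_1)$ is $H^0(A_1(-D))$,
and its intersection with $H^1(B_1^{-1})$ is the annihilator of $H^0(B_1(-D))$.
By Lemma~\ref{mult}(1), these two spaces of sections generate the ideal of $D$.
So $\Gamma_1$ determines $D$. Then $\Gamma_1$ and $\Gamma_2$ determine $\epsilon$
by \eqref{graph}, since Lemma~\ref{mult}(2) is dual to the injectivity of
\begin{equation}\label{inj}
H^1(L^{-1}(2D))\longrightarrow
\bigoplus_{i=1,2}\Hom\big(H^0(A_i(-D)),H^1(B_i^{-1}(D))\big).
\end{equation}

The ramification locus is closed and $\CC^*$-stable, so it is enough to show that
it contains no fixed point $x_D$. At such a point,
$$\Gamma=H^0(A(-D))\oplus H^0(B^{-1}(D)|_D),\qquad
W/\Gamma=H^0(A|_D)\oplus H^1(B^{-1}(D)),$$
and the tangent space $\Hom(\Gamma,W/\Gamma)$ splits into four blocks. Consider
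three families of admissible pairs through $x_D$.

\smallskip\noindent$(0)$ Move $D$ in $C^{(j)}$ and keep $\epsilon=0$. By
Nakayama's lemma, the above recipe for recovering $D$ also works over the dual
numbers. So the differential has rank $j$. Its image lies in the diagonal blocks.

\smallskip\noindent$(+)$ Fix $D$ and move $\epsilon$. The differential is the map
\eqref{inj}, of rank $2n-2j$.

\smallskip\noindent$(-)$ Fix $E=\cO(D)\oplus L(-D)$ and take $s=(1_D,y)$, with
$y\in H^0(L(-D))$. Projection to the first factor gives a map $Q\to\cO(D)|_D$,
and $s\wedge(b,b')=1_Db'-yb$. Therefore
\begin{equation}\label{minus}
\Gamma=\{(a,b)\in H^0(A)\oplus H^0(B^{-1}(D)|_D),\ a|_D=-yb\}.
\end{equation}
The restriction $y|_D$ is arbitrary, because $H^1(L(-2D))=0$. So the differential
has rank $j$, and its image lies in the remaining blocks.

\smallskip
The three images are independent, so the differential of $(\varphi_1,\varphi_2)$
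at $x_D$ has rank $2n$. Thus $(\varphi_1,\varphi_2)$ is a monomorphism, hence
separated and quasi-finite, and $\cM$ is quasi-projective by Zariski's main
theorem.
\end{proof}

\begin{lem}\label{pic}
The group $\Pic\cM$ is generated by the prime divisor
$\partial=\overline{\cM_1}$. The map $e\mapsto[\gamma_1(e)+\gamma_2(e)]$ extends
to an equivariant monomorphism $\varphi:\cM\to X\setminus\ell$, and
$\varphi^*\cO(1)=\cO(\partial)$.
\end{lem}

\begin{proof}
The first claim holds because $\cM_0$ is an affine space and $\cM_j$ has
codimension $j$. The determinant of $\Gamma_i\to H^0(A_i)$ is a section of
$\det\Gamma_i^*$ which vanishes exactly outside $\cM_0$. By \eqref{minus} with
$j=1$, its divisor is $\partial$. This identifies both $\det\Gamma_1^*$ and
$\det\Gamma_2^*$ with $\cO(\partial)$. The two sets of Pl\"ucker coordinates
together then define a morphism $\varphi:\cM\to\PP$, which is the given one on
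$\cM_0$. It is a monomorphism, since $\varphi_1$ and $\varphi_2$ are obtained
from it by linear projections. Its image misses $\ell$, because $\Gamma_i$ has a
nonzero projection to $H^0(A_i)$.
\end{proof}

\subsection{The missing points lie on a line}

\begin{prop}\label{proper}
The morphism $\varphi:\cM\to X\setminus\ell$ is an isomorphism.
\end{prop}

We will use degenerations of pairs over $R=\CC[[t]]$, with fraction field $K$. A
\emph{model} of a pair $(E,s)$ over $K$ is a vector bundle $\cE$ on $C_R$ with
generic fibre $E$, such that $\delta$ extends to an isomorphism
$\det\cE\simeq L_R$ and $s$ extends to a section of $\cE$. We denote the special
fibre by $(E_0,s_0)$.

\begin{lem}\label{model}
Let $(E,s)$ be a pair over $K$, with $E$ semistable and $s\neq0$. After adjoining
a root of $t$, it has a model such that either $(E_0,s_0)$ is admissible, or
$E_0$ is semistable and $s_0=0$.
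\end{lem}

\begin{proof}
By Langton's theorem \cite{langton}, $E$ extends to a bundle $\cE$ with
semistable special fibre. After adjoining $t^{1/2}$ and multiplying $\cE$ by a
power of the new uniformizer, which we call $t$ again, we may suppose that
$\det\cE=L_R$. Write $s=t^{-k}s'$, where $s'$ is a section of $\cE$ with
$s'_0\neq0$. By semistability, $s_0'$ has at most $n$ zeros, counted with
multiplicities. If $k<0$ we are done.

If $k\geq0$, let $\cE'$ be the kernel of
$$t^{-k}\cE\longrightarrow t^{-k}L_R/t^kL_R,\qquad x\mapsto s'\wedge x.$$
The target has no zero-dimensional associated point, so $\cE'$ is locally free on
the regular surface $C_R$. At the generic point of the special fibre, complete
$s'$ to a basis $(s',w)$ of $\cE$. Then $(s,t^kw)$ is a basis of $\cE'$. Hence
$\cE'$ is a model with $s_0\neq0$. Multiplication by $t^k$ maps $\cE'$ to $\cE$
and $s$ to $s'$, so the divisor $D$ of zeros of $s_0$ has degree at most $n$. If
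this degree is smaller than $n$, the special fibre is admissible.

If $\deg D=n$, let $\cE''$ be the kernel of the surjection from $\cE'$ to the
quotient $L(-D)$ of its special fibre. This bundle contains $s$ and has
determinant $tL_R$. Its special fibre is an extension of two line bundles of
degree $n$, so it is semistable. After adjoining $t^{1/2}$, the bundle
$t^{-1/2}\cE''$ is a model with the same special fibre, on which $s$ vanishes.
\end{proof}

\begin{lem}\label{line}
Suppose that a $K$-point $(E,s)$ of $\cM_0$ has a model $\cE$ with $E_0$
semistable and $s_0=0$. Then its image in $\PP$ specializes to a point of $\ell$.
\end{lem}

\begin{proof}
A nonzero map $B_i\to E_0$ is the inclusion of a subbundle, with quotient $A_i$.
Since $B_2$ is isomorphic neither to $B_1$ nor to $A_1$, such maps cannot exist
for both indices. Fix $i$ such that $H^0(E_0\otimes B_i^{-1})=0$. The same
vanishing holds for $E$, which is also semistable.

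The $R$-module $H^0(\cE)$ is free of rank $2n$ and commutes with base change. Let
$\Aff=\Spec R[\sigma_1,\dots,\sigma_{2n}]$ be the corresponding affine space of
sections $\sigma$, and $\Aff^\circ$ the open subset where $(\cE,\sigma)$ is
admissible. In a geometric fibre, a section which is not admissible lies in a
line subbundle of degree $n$. A semistable bundle of rank two and degree $2n$ has
at most a $\PP^1$ of such subbundles. So these sections form a set of dimension
at most $n+1\leq2n-2$, and $\Aff\setminus\Aff^\circ$ has codimension at least
two.

Since $R[\sigma]$ is factorial, the morphism $\Aff^\circ\to\cM\to\PP$ is
therefore given by polynomials $f\in R[\sigma]$, one for each minor, with no
common zero on $\Aff^\circ$. The polynomial attached to $\det\mu_i$ vanishes
nowhere on $\Aff^\circ$, because $\Gamma_i\to H^1(B_i^{-1})$ is injective there
by our choice of $i$. It is thus a unit of $R$.

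Replacing $\sigma$ by $\lambda\sigma$ multiplies both arrows of
$0\to\cO\to E\to L\to0$ by $\lambda$, hence the class $e$ by $\lambda^{-2}$. So
the polynomial $f$ attached to a minor of size $k$ is homogeneous of degree
$2(n-k)$. As $s_0=0$, we get $f(s)\in tR$ whenever $k<n$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{proper}]
By Zariski's main theorem, $\cM$ is an open subset of the normalization $X^\nu$.
Let $x\in X^\nu$ be a point which does not lie over $\ell$. Consider the open
subset of $\cM_0$ where $\mu_1(e)$ is invertible. It is not empty: take for
$e\in H^0(L)^*$ a sum of evaluations at $n$ general points. On this subset
$H^0(E\otimes B_1^{-1})=0$, so $E$ is semistable.

Choose an arc $\Spec R\to X^\nu$ centered at $x$, with generic point in this
subset. By Lemmas~\ref{model} and~\ref{line}, after a ramified base change the
generic point extends to a morphism $\Spec R\to\cM$. Since $X^\nu$ is separated,
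$x$ belongs to $\cM$. Thus $\varphi$ is finite onto $X\setminus\ell$. A finite
monomorphism is a closed immersion, and $X$ is reduced.
\end{proof}

\subsection{The fixed components and the canonical class}

From now on we identify $\cM$ with $X\setminus\ell$. Its fixed locus is the union
of the $C^{(j)}$, for $0\leq j<n$. We write $m=n-j$.

On $C^{(j)}$, let $\eta$ be the class of the divisors containing a given point,
and $\theta$ the class of a fibre of the Abel map. For $j=0$ both are zero. For
$j\geq1$ we have $\theta^2=0$ and $\int\eta^j=\int\eta^{j-1}\theta=1$. Let
$\Delta\subset C^{(j)}\times C$ be the universal divisor and $\pi$ the first
projection. For a line bundle $M$ of degree $d$ on $C$, the
Grothendieck--Riemann--Roch theorem gives \cite[VIII.2]{acgh}
\begin{equation}\label{grr}
\ch R\pi_*M(k\Delta)=e^{k\eta}(d+kj-k^2\theta).
\end{equation}

Let $u$ be the equivariant parameter. Linearize $\cO(1)$ so that $\CC^*$ acts
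trivially on its restriction to $\ell$, and denote by $h$ its equivariant first
Chern class. Let $N_j$ be the normal bundle of $C^{(j)}$ in $\cM$.

\begin{lem}\label{classes}
Set $a=u+2\eta$ and $b=u+\eta$. On $C^{(j)}$ we have
\begin{align*}
h&=ma+2\theta,\\
\ch T\cM&=e^\eta(j-\theta)+e^a(2m+4\theta)+e^{-b}(2n-j-\theta)-e^{-a}(2m-4\theta),\\
\Eu(N_j)&=(-1)^j\,b^{2n-j}(1+\theta/b),
\end{align*}
where $\Eu$ is the equivariant Euler class. Moreover $K_\cM=-3H$.
\end{lem}

\begin{proof}
The bundle $\Gamma$ restricts to
$\pi_*A(-\Delta)\oplus\pi_*(B^{-1}(\Delta)|_\Delta)$. By \eqref{grr}, each summand
has ordinary first Chern class $-m\eta-\theta$. Before twisting the
linearization, $\cO(-1)$ has weight $j$ on $C^{(j)}$ and weight $n$ on $\ell$.
This gives $h$.

The universal pair over $C^{(j)}$ is $(\cO(\Delta)\oplus L(-\Delta),1_\Delta)$,
and the complex \eqref{complex} is the sum of
$$[\cO\to\cO(\Delta)],\qquad[L^{-1}(2\Delta)\to0],\qquad
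[L(-2\Delta)\to L(-\Delta)].$$
These correspond to the families $(0)$, $(+)$, $(-)$, and have weights $0,1,-1$.
The Chern character follows from \eqref{grr}. Since $\theta^2=0$, we have
$e^x(r+c\theta)=(r-1)e^x+e^{x+c\theta}$, so a class with this Chern character has
Euler class $x^r(1+c\theta/x)$. The two factors involving $a$ cancel, which
leaves the stated value of $\Eu(N_j)$.

By Lemma~\ref{pic}, $K_\cM$ is a multiple of $H$. On the curve $C^{(1)}$, the
formulas with $u=0$ give $\deg H=2n$ and $\deg T\cM=6n$.
\end{proof}

\subsection{Linear sections}

\begin{lem}\label{coh}
We have $H^2(\cM,\ZZ)=\ZZ H$ and $H^3(\cM,\ZZ)\simeq H^1(C,\ZZ)(-1)$.
\end{lem}

\begin{proof}
The stratum $\cM_j$ is the attracting set of $C^{(j)}$. It is therefore smooth,
and an affine space bundle over $C^{(j)}$ \cite{bb}. For the open subsets
$U_j=\cM_0\cup\dots\cup\cM_j$ we get Gysin sequences
$$H^{k-2j}(C^{(j)})(-j)\to H^k(U_j)\to H^k(U_{j-1})\to H^{k+1-2j}(C^{(j)})(-j),$$
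with integer coefficients. By induction on $j$, the group $H^k(U_j)$ is pure of
weight $k$. The last term is pure of weight $k+1$, and it has no torsion because
$C^{(j)}$ is a projective bundle over $C$. So the last arrow is always zero. Only
$j=1$ contributes in degrees two and three, and $H^2$ is generated by the class
of $\partial$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}, except for the degree]
The first sentence follows from Lemma~\ref{smooth} and Proposition~\ref{proper}.
A general linear subspace of codimension two does not meet $\ell$. So the
projective variety $V$ is contained in $\cM$. It is smooth by Bertini's theorem,
and $K_V=-H$ by adjunction.

We now apply the Lefschetz theorem for quasi-projective varieties
\cite[Part II, 1.2]{gm}. If $Y$ is a smooth connected locally closed subvariety
of a projective space, and $Z$ is a general linear section, it says that
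$H^k(Y,\ZZ)\to H^k(Z,\ZZ)$ is an isomorphism for $k<\dim Z$. Since $\dim V\geq4$,
the variety $V$ is connected and Lemma~\ref{coh} holds for $V$. Finally
$\Pic V=H^2(V,\ZZ)=\ZZ H$, because $V$ is Fano.
\end{proof}

\begin{rem}
For a rational curve, the analogue of $\mu_i(e)$ is a Hankel matrix. A matrix of
size $n\times(n+1)$ is Hankel exactly when deleting its first or its last column
leaves a symmetric matrix. The closure of the corresponding graphs is the odd
biisotropic Grassmannian of $n$-planes in $\CC^{2n+1}$, studied in \cite{fk,kuz}.
One may regard $X$ as its counterpart in genus one.
\end{rem}

\section{Intersection numbers}

\subsection{A localization formula}

The space $\cM$ is not compact, and $V$ is not stable under $\CC^*$. Localization
applies nevertheless, because the boundary of $\cM$ lies on a line.

\begin{lem}\label{loc}
Let $\alpha$ be a polynomial of degree $2n-2$ in $h$ and the equivariant Chern
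classes of $T\cM$. Then the integral over $V$ of the underlying ordinary class is
$$\int_V\alpha=\sum_{j=0}^{n-1}\int_{C^{(j)}}\frac{h^2\,\alpha}{\Eu(N_j)}.$$
\end{lem}

\begin{proof}
Choose an equivariant projective resolution $\tilde X\to X$ which is an
isomorphism over $\cM$. Extend $T\cM$ to an equivariant coherent sheaf on
$\tilde X$. This extends $\alpha$. Since $V$ is cut out in $\tilde X$ by two
sections of $\cO(1)$, the left hand side equals $\int_{\tilde X}h^2\alpha$. Apply
the localization formula \cite{ab} on $\tilde X$. The fixed components other than
the $C^{(j)}$ map to $\ell$. By our choice of linearization, $h$ restricts to an
ordinary class on $\ell$, so $h^2$ vanishes on these components.
\end{proof}

In the computations we set $u=1$. The integral over $C^{(j)}$ of
$f(\eta)+\theta g(\eta)$ is the coefficient of $\eta^j$ in $f+\eta g$, including
for $j=0$.

\subsection{The degree}

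The next statement completes the proof of Theorem~\ref{main}.

\begin{prop}\label{degree}
The degree of $X$, and of $V$, is $n\tau_n$.
\end{prop}

\begin{proof}
Take $\alpha=h^{2n-2}$ in Lemma~\ref{loc}. By Lemma~\ref{classes}, the
contribution $I_j$ of $C^{(j)}$ is the coefficient of $\eta^j$ in
$$(-1)^jm^{2n-1}(1+\eta)^{j-1}\Big(\frac{1+2\eta}{1+\eta}\Big)^{2n-1}
\Big(m\,\frac{1+2\eta}{1+\eta}+4n\eta\Big).$$
Put $z=\eta/(1+\eta)$. Then $(1+\eta)^{j-1}\eta^{-j-1}d\eta=z^{-j-1}dz$, so $I_j$
is the coefficient of $z^j$ in
$(-1)^jm^{2n-1}(1+z)^{2n-1}\big(m(1+z)+4nz/(1-z)\big)$. That is,
$$I_j=(-1)^j\binom{2n}{j}(n-j)^{2n}
+4n(-1)^j(n-j)^{2n-1}\sum_{i<j}\binom{2n-1}{i}.$$

For a monic polynomial $P$ of degree $d$ one has
$\sum_i(-1)^i\binom diP(n-i)=d!$. By the symmetry $j\leftrightarrow2n-j$, the
first terms of the $I_j$ add up to $(2n)!/2$. For the second terms, let $P$ be
the Euler polynomial of degree $2n-1$. It is monic and satisfies
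$$P(x)+P(x+1)=2x^{2n-1},\qquad P(1-x)=-P(x),\qquad
P(0)=(-1)^n2^{1-2n}\tau_n.$$
The first identity gives
$2\sum_{j=i+1}^n(-1)^j(n-j)^{2n-1}=(-1)^nP(0)-(-1)^iP(n-i)$. So the second terms
add up to
$$2n\sum_{i=0}^{n-1}\binom{2n-1}{i}\big((-1)^nP(0)-(-1)^iP(n-i)\big)
=2n\Big(\frac{\tau_n}{2}-\frac{(2n-1)!}{2}\Big),$$
by the symmetry $i\leftrightarrow2n-1-i$. The total is $n\tau_n$.
\end{proof}

\subsection{The fourfold}

\begin{proof}[Proof of Theorem~\ref{four}]
Let $n=3$ and $p_k=k!\,\ch_k(T\cM)$. Denote by $\omega$ the class of a point in
$C^{(1)}$ or $C^{(2)}$. Lemma~\ref{classes} gives the following restrictions.
$$\begin{array}{c|ccc}
 & C^{(0)} & C^{(1)} & C^{(2)}\\ \hline
h & 3 & 2+6\omega & 1+2\eta+2\theta\\
p_2 & 6 & 5+12\omega & 4+8\eta+2\theta+6\omega\\
p_3 & 6 & 3+54\omega & 12\eta+21\theta+126\omega\\
p_4 & 6 & 5+24\omega & 4+16\eta+4\theta+36\omega\\
h^2/\Eu(N_j) & 9 & -4 & 1+3\theta-9\omega
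\end{array}$$
By Lemma~\ref{loc}, we have on $V$
\begin{align*}
H^4&=729-768+87=48, & H^2p_2&=486-672+162=-24,\\
Hp_3&=162-504+252=-90, & p_2^2&=324-480+192=36,\\
p_4&=54-96+48=6.
\end{align*}
The power sums of the Chern roots of $V$ are $q_k=p_k-2H^k$. Thus $q_1=H$ and
$$H^2q_2=-120,\qquad Hq_3=-186,\qquad q_2^2=324,\qquad q_4=-90.$$
Newton's identities yield the stated Chern numbers. As a check, the Todd genus is
$$\frac{-c_1^4+4c_1^2c_2+3c_2^2+c_1c_3-c_4}{720}=\frac{-48+336+459+6-33}{720}=1,$$
as it must be. By Riemann--Roch and Kodaira vanishing,
$$h^0(-K_V)=1+\frac{2c_1^4+c_1^2c_2}{12}=16,\qquad
\chi(\Omega^1_V)=4-\frac{c_1c_3+2c_4}{12}=-2.$$
We know that $h^{p,0}=0$ for $p>0$, and Theorem~\ref{main} gives
$h^{1,1}=h^{1,2}=1$. Hence $h^{1,3}=2$, and $c_4=33$ then gives $h^{2,2}=29$.

A smooth anticanonical divisor has Picard number one by the Lefschetz theorem.
Its Chern classes satisfy $c_2H=c_1^2c_2(V)=84$ and
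$c_3=(c_1c_3-c_1^2c_2)(V)=-78$.
\end{proof}

\begin{rem}
The same numbers give $\chi(T_V)=-26$. This agrees with a parameter count. The
sixfold $X$ spans a $\PP^{17}$, and it carries an action of
$\CC^6\rtimes\CC^*$. So the curve and the linear section depend on $1+32-7=26$
parameters. We have not proved that every small deformation of $V$ arises in this
way.
\end{rem}

\section{A toric degeneration}

We now let $C$ degenerate to a cycle $C_0$ of $2n$ smooth rational curves,
indexed by $\ZZ/2n$. Let $A_1$ have degree one on the odd components and degree
zero on the even ones, and let $B_1$ have the opposite degrees. Define $B_2$ and
$A_2$ by multiplying the gluings of $B_1$ and $A_1$ at one node by $c$ and
$c^{-1}$ respectively, for some scalar $c\neq0,1$. All these line bundles have no
$H^1$, and the definition of $X$ makes sense.

\begin{lem}\label{hibi}
For the curve $C_0$, the homogeneous coordinate ring of $X$ is the Hibi ring of
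the crown. It is normal and Cohen--Macaulay, of degree $n\tau_n$.
\end{lem}

\begin{proof}
The space $H^0(A_1)$ has a basis indexed by the even components. The section
attached to a component is nonzero there, and is supported on that component and
its two neighbours. The same holds for $H^0(B_1)$ and the odd components. The
product of two such sections is zero unless the two components meet. The nonzero
products form a basis of $H^0(L)$, indexed by the nodes.

So $\mu_1$ is the bipartite adjacency matrix of a cycle of length $2n$, with
independent variables $x_1,\dots,x_{2n}$ on the edges. In suitable bases, $\mu_2$
is obtained from it by multiplying one entry by $c$. A proper induced subgraph of
the cycle has at most one perfect matching, so each nonzero minor of size less
than $n$ is a monomial. The two determinants span the same space as
$x_1x_3\cdots x_{2n-1}$ and $x_2x_4\cdots x_{2n}$. Hence the minors span the same
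space as the monomials $\prod_{k\in S}x_k$, where $S\subset\ZZ/2n$ contains no
two consecutive elements.

Regard $\ZZ/2n$ as the crown, with the odd elements minimal. Replacing the odd
part of $S$ by its complement in the set of odd elements is a bijection onto the
order ideals. On exponents this is a unimodular affine transformation. We thus
obtain the Hibi ring, which is normal and Cohen--Macaulay \cite{hibi}. Its degree
is the number of linear extensions of the crown \cite{stanley}. There are $n$
choices for the largest element. What remains is a zigzag with $2n-1$ elements,
whose linear extensions are the $\tau_n$ alternating permutations.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{toric}]
Consider a family of data $(C,A_i,B_i)$ over a smooth connected affine curve $T$,
each member being either as in the introduction or as in Lemma~\ref{hibi}.
Working locally on $T$, trivialize the cohomology bundles. Let
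$\cR\subset\cO(T)[x_1,\dots,x_{2n},z]$ be the subalgebra generated by the
products of $z$ with the minors, graded by the degree in $z$. It is a domain,
flat over $T$.

For each $t\in T$, the fibre $\cR_t$ surjects onto the homogeneous coordinate
ring of $X_t$, and this is an isomorphism for very general $t$. By
Proposition~\ref{degree} and Lemma~\ref{hibi}, both rings have degree $n\tau_n$
for every $t$. Since $\Spec\cR_t$ is equidimensional, it is generically reduced,
and its support is the cone over $X_t$. Hironaka's lemma
\cite[III.9.12]{hartshorne} states that such a fibre is reduced at each point
where its support is normal.

Suppose first that all the curves are smooth. Then
$\operatorname{Proj}\cR\to T$ is smooth away from $\ell$. Near any given $t$, a
general linear section of codimension two is therefore a smooth projective
family. The data $(C,A_i,B_i)$ are parametrized by a connected variety, so the
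manifolds $V$ are deformation equivalent.

Now take a smoothing of $C_0$. After an \'etale base change the line bundles
$A_1,B_1,B_2$ extend, since they are defined by divisors supported on smooth
points. We put $L=A_1\otimes B_1$ and $A_2=L\otimes B_2^{-1}$. On $C_0$, the
bundles $A_1\otimes B_i^{-1}$ and $B_1\otimes B_2^{-1}$ have no nonzero section.
So $A_1,B_1,B_2$ are pairwise non-isomorphic on the nearby curves. By Hironaka's
lemma, $\cR_0$ is the Hibi ring. Thus $X_0$ is a flat limit of our varieties
$X_t$, and cutting with two general hyperplanes gives the required smoothing.

For $t$ close to $0$, the ring $\cR_t$ is Cohen--Macaulay and generically
reduced, so it is the coordinate ring of $X_t$. It follows that $h^0(V,H)+2$ is
the dimension of the degree one part of the Hibi ring. This is the number of
subsets of $\ZZ/2n$ with no two consecutive elements, which is the Lucas number
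of index $2n$. By Kodaira vanishing, $h^0(-K_V)$ is a deformation invariant, so
the formula holds for all $V$.
\end{proof}

For $n=3$ we recover $h^0(-K_V)=18-2=16$, in agreement with Theorem~\ref{four}.

\end{document}
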